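\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{hyp}[thm]{Hypothesis}

\newcommand{\defbold}{\textbf}
\newcommand{\inv}{^{-1}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Qb}{\mathbb{Q}}

\title{Cocompact automorphism groups of affine buildings\\ and the Moufang condition at a vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a thick, locally finite, irreducible affine building of dimension $2$, with polygon at infinity $\Delta$. A group of automorphisms of $X$ is \defbold{Moufang at} a vertex $v$ of $\Delta$ if it contains a transitive root group for every root with $v$ in its interior.

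We show that every nondiscrete closed cocompact group of type-preserving automorphisms of $X$ is Moufang at some vertex. If the group is not unimodular, then it fixes such a vertex, and $\Delta$ is an elation polygon; in type $\tilde{A}_2$ this means a translation plane or its dual. Otherwise the group is Moufang at every vertex. We also construct exotic buildings with a nondiscrete cocompact automorphism group in each of the types $\tilde{A}_2$, $\tilde{C}_2$ and $\tilde{G}_2$.
\end{abstract}

\section{Introduction}

Let $X$ be a thick, locally finite building of type $\tilde{A}_2$, $\tilde{C}_2$ or $\tilde{G}_2$, with its CAT(0) metric and its complete system of apartments. We denote by $\Aut(X)$ the locally compact group of type-preserving automorphisms, which is open and of finite index in the group of all automorphisms. For a group $G$, the subgroup fixing each of $x_1,\dots,x_n$ is $G(x_1,\dots,x_n)$. The boundary $\Delta$ of $X$ is a thick generalized $m$-gon, with $m = 3,4,6$ respectively, on which $\Aut(X)$ acts faithfully. A \defbold{root} of $\Delta$ is a path $\alpha$ of $m$ chambers without backtracking. Its \defbold{root group} $U_\alpha$ consists of the automorphisms of $\Delta$ that fix every chamber containing an interior vertex of $\alpha$; it acts freely on the apartments containing $\alpha$. The building $X$ is \defbold{Bruhat--Tits} if all these actions are transitive, and \defbold{exotic} otherwise. We say that $G \le \Aut(X)$ is \defbold{Moufang at} a vertex $v$ of $\Delta$ if $G \cap U_\alpha$ is transitive on the apartments containing $\alpha$ whenever $v$ is an interior vertex of $\alpha$.

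Bruhat--Tits buildings come from algebraic groups over local fields, and their automorphism groups are nondiscrete and cocompact. These two properties do not characterize them: Van Maldeghem \cite{VM90} found exotic buildings of type $\tilde{A}_2$ with a nondiscrete vertex-transitive automorphism group. His groups fix a vertex at infinity and are not unimodular. The problem considered here is to determine what a nondiscrete cocompact group does force, with no assumption of transitivity or unimodularity. The answer is the Moufang condition at a vertex. All results stated in this introduction are proved in Section~\ref{sec:proofs}.

\begin{thm}\label{thm:main}
Let $G$ be a closed subgroup of $\Aut(X)$ acting cocompactly on $X$. Then exactly one of the following holds.
\begin{enumerate}[(a)]
\item $G$ is discrete.
\item $G$ is Moufang at every vertex of $\Delta$. In particular, $X$ is Bruhat--Tits.
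\item $G$ fixes a vertex of $\Delta$, and is Moufang at every vertex that it fixes.
\end{enumerate}
\end{thm}

Case (c) is described by the following local statement, which says in particular that $\Delta$ is an elation polygon.

\begin{thm}\label{thm:local}
Let $G \le \Aut(X)$ be closed, and let $v$ be a vertex of $\Delta$ such that $G(v)$ acts cocompactly on $X$. Then $G(v)$ has a normal subgroup $U$ that fixes every chamber containing $v$, acts sharply transitively on the vertices opposite $v$, and is Moufang at $v$.
\end{thm}

In none of the three types does case (c) force $X$ to be Bruhat--Tits.

\begin{thm}\label{thm:examples}
Let $p$ be a prime, let $K$ be a quadratic extension of $\Qb_p$, and let $X_0$ be the Bruhat--Tits building of $\SL_3(K)$, $\Sp_4(\Qb_p)$ or $\mathrm{G}_2(\Qb_p)$. Then there is an exotic building, with the same type and the same vertex links as $X_0$, whose automorphism group is nondiscrete and cocompact.
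\end{thm}

We record two consequences. The first is false for trees, as shown by the closure of the Baumslag--Solitar group $\mathrm{BS}(2,3)$ acting on its Bass--Serre tree.

\begin{cor}\label{cor:unimodular}
A closed cocompact subgroup of $\Aut(X)$ is unimodular if and only if it fixes no point of $\Delta$.
\end{cor}

\begin{cor}\label{cor:planes}
Let $X$ be of type $\tilde{A}_2$. If $\Aut(X)$ is nondiscrete and cocompact, then $\Delta$ or its dual is a translation plane. If some cocompact subgroup of $\Aut(X)$ fixes a chamber of $\Delta$, then $\Delta$ is a semifield plane.
\end{cor}

The next remark relates these statements, and the methods behind them, to earlier work.

\begin{rem} \
\begin{enumerate}[(1)]
\item The closest published results are those of Radu \cite{Radu} in type $\tilde{A}_2$. He shows that a building with nondiscrete automorphism group is Bruhat--Tits if the group is transitive on the panels of each type, and also under hypotheses that include vertex-transitivity, unimodularity and prime order. He raises the question of weakening panel-transitivity, and points to the examples of \cite{VM90} as an obstruction. By Theorem~\ref{thm:main}, a fixed vertex at infinity is the only obstruction. If $\Aut(X)$ contains a cocompact lattice then case (c) cannot occur, by Corollary~\ref{cor:unimodular}; this is the situation of a question of Steger recorded in \cite{Radu}.

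\item Caprace and Monod \cite[Theorem~D]{CM15} prove that $\Delta$ is Moufang when \emph{every} point at infinity has a cocompact stabilizer, extending work of Van Maldeghem and Van Steen \cite{VMVS}. Theorem~\ref{thm:local} needs the hypothesis at one vertex only. We follow \cite{CM15} in using contraction groups in place of unipotent radicals.

\item The step that turns a single automorphism into a transitive group is proved here using an elementary lemma from Reid's work on $2$-by-block-transitive actions \cite{Reid}. In such an action every proper subgroup containing a point stabilizer lies in the block stabilizer, so a normal subgroup that moves one block is transitive on points. We apply this to the ends of a panel tree, where the required normality is provided by projectivities. The idea of combining projectivities with the dynamics of singular geodesics is due to Bader, Caprace and L\'ecureux \cite{BCL}. The extraction of elations from nondiscreteness has a forerunner in \cite{VMVS} and \cite{Radu}, and Proposition~\ref{prop:minimal} is suggested by the description of cocompact subgroups of semisimple Lie groups in \cite{Witte}.

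\item We know of no earlier examples as in Theorem~\ref{thm:examples} of type $\tilde{C}_2$ or $\tilde{G}_2$. The construction accepts any sufficiently small deformation of a certain representation of a free group. We do not attempt to list the buildings in case (c) up to isomorphism.
\end{enumerate}
\end{rem}

\paragraph{Structure of article}
Section 2 collects the facts we need about buildings and trees. In Section 3 we first treat groups that fix a vertex at infinity and construct the examples, and then turn to groups that fix no such vertex.

\section{Preliminaries}

\subsection{Generalities on the building at infinity}

General references are \cite{AB}, \cite{BH}, \cite{Ronan} and \cite{Weiss}. Throughout, $G$ is a closed subgroup of $\Aut(X)$. A sequence $(g_n)$ in $G$ is \defbold{bounded} if $(g_nx)$ is bounded for some $x \in X$. Bounded sequences have convergent subsequences, and $g_n \to g$ means that $g_n$ eventually agrees with $g$ on each bounded set.

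Chambers of $\Delta$ are arcs of length $\pi/m$. Two points of $\Delta$ are \defbold{opposite} if they are at distance $\pi$, or equivalently are the ends of a geodesic line. The \defbold{type} of a point of $\Delta$ is its position in a model chamber. The points of one type form a compact metrizable space in the cone topology, and convergent sequences in $\Delta$ will always have constant type. We topologize the chambers through their midpoints; the point of a given type in a chamber depends continuously on the chamber. We use the following known facts.

\begin{enumerate}[(B1)]
\item Only finitely many segments of a given type and length start at a given point $x \in X$. Thus $\xi_n \to \xi$ if and only if the rays $[x,\xi_n)$ and $[x,\xi)$ share initial segments of length tending to infinity. Since local geodesics are geodesics, this has the following consequence. If a point or compact segment $I$ lies on a line from $\xi'$ to $\xi$, and $\xi'_n \to \xi'$ and $\xi_n \to \xi$, then for large $n$, $I$ lies on a line from $\xi'_n$ to $\xi_n$.

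\item If $\xi'$ is opposite $\xi$, then every ray to $\xi$ has a subray lying on a line from $\xi'$ to $\xi$.

\item (See \cite[Chapter~10]{Ronan}.) Let $v$ be a vertex of $\Delta$. The rays to $v$, taken up to sharing a subray, are the points of the \defbold{panel tree} $T_v$. This is a locally finite tree with all degrees at least $3$, whose ends correspond to the chambers containing $v$. The natural map $X \to T_v$ is $1$-Lipschitz. For $v'$ opposite $v$, let $Y(v',v)$ be the union of the lines from $v'$ to $v$. There is an isometry $\phi: T_v \times \Rb \to Y(v',v)$, called a \defbold{chart}, such that $\phi(\{y\} \times [0,\infty))$ represents $y$. The apartments having $v'$ and $v$ at infinity are the sets $\phi(\lambda \times \Rb)$, for $\lambda$ a line of $T_v$.

\item (Tits \cite[Theorem~4.1.1]{Tits74}.) Let $u,v$ be adjacent vertices of an apartment of $\Delta$. An automorphism that fixes this apartment pointwise and acts trivially on $T_u$ and $T_v$ is trivial.

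\item (Knarr \cite{Knarr}.) The lines between opposite vertices $v,v'$ define an isometry $T_v \to T_{v'}$, the \defbold{perspectivity}. A composite of perspectivities starting and ending at $T_v$ is a \defbold{projectivity}. The projectivities act $2$-transitively on the ends of $T_v$.

\item (Bux and Wortman \cite{BuxWortman}.) Horospheres in a thick irreducible affine building of dimension $d$ are $(d-2)$-connected. In particular, horospheres in $X$ are connected.
\end{enumerate}

For $g \in G(v)$, write $\bar{g}$ for the induced automorphism of $T_v$. The Busemann character $\beta: G(v) \to \Rb$ is the homomorphism such that, for every chart $\phi$ and every $y \in T_v$,
\begin{equation}\label{eq:chart}
g\phi(y,t) = \phi(\bar{g}y,t+\beta(g)) \quad \text{for all sufficiently large } t.
\end{equation}
It vanishes on elements that fix a point of $X$. If $g$ also fixes $v'$, then (\ref{eq:chart}) holds for all $t$. Set
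\[
H_v = \{\bar{g} \mid g \in G(v),\ \beta(g)=0\}, \qquad H_{v',v} = \{\bar{g} \mid g \in G(v',v),\ \beta(g)=0\}.
\]
Since bounded sequences subconverge, $H_{v',v}$ is closed in $\Aut(T_v)$. The perspectivity conjugates $H_{v',v}$ to $H_{v,v'}$.

\subsection{Limits of conjugates}

\begin{lem}\label{lem:attract}
Let $\gamma$ be a line from $\xi'$ to $\xi$, let $t_n \to +\infty$, and let $g_n \in G$ be such that $g_n\inv\gamma(t_n)$ is bounded and $g_n\inv\xi' \to \eta'$. Then $g_n\eta \to \xi$ for every $\eta$ opposite $\eta'$.
\end{lem}

\begin{proof}
Take $x$ on a line from $\eta'$ to $\eta$. By (B1), for large $n$ there is a line $\gamma_n$ from $\xi'$ to $g_n\eta$ with $\gamma_n(t_n) = g_nx$. The distances $d(\gamma_n(t_n),\gamma(t_n))$ are bounded, say by $D$. As $\gamma_n$ and $\gamma$ both start at $\xi'$, convexity gives $d(\gamma_n(t),\gamma(t)) \le D$ for all $t \le t_n$. Hence $g_n\eta \to \xi$.
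\end{proof}

\begin{lem}\label{lem:charts}
Let $\phi$ be a chart for $Y(v',v)$, let $t_n \to +\infty$, and let $g_n \in G$ be such that $g_n\phi(y_0,t_n)$ is bounded for some $y_0 \in T_v$. After passing to a subsequence, $g_nv'$ and $g_nv$ converge to opposite vertices $u'$ and $u$, and the maps $\phi_n(y,t) = g_n\phi(y,t+t_n)$ converge to an isometry $\psi$ from $T_v \times \Rb$ onto $Y(u',u)$. Moreover, if $g \in G(v)$ and $\beta(g)=0$, then $(g_ngg_n\inv)$ is bounded, and each of its limit points $h$ satisfies $h\psi(y,t) = \psi(\bar{g}y,t)$ for all $y$ and $t$.
\end{lem}

\begin{proof}
By the Arzel\`a--Ascoli theorem, a subsequence of $(\phi_n)$ converges to an isometric embedding $\psi$. The ends $u',u$ of the line $\psi(y_0,\cdot)$ are the limits of $g_nv'$ and $g_nv$. All the lines $\psi(y,\cdot)$ are parallel, so the image of $\psi$ lies in $Y(u',u)$. By (B1), each point of $Y(u',u)$ lies in the image of $\phi_n$ for large $n$. Its preimages are bounded, so it lies in the image of $\psi$. Finally, for fixed $(y,t)$ and large $n$, equation (\ref{eq:chart}) gives $g_ngg_n\inv\phi_n(y,t) = \phi_n(\bar{g}y,t)$, which proves the last assertion.
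\end{proof}

\begin{lem}[{Baumgartner and Willis \cite[Theorem~3.8]{BW}}]\label{lem:BW}
Let $\theta$ be an automorphism of a metrizable totally disconnected locally compact group $P$, let $L = \theta(L)$ be a closed subgroup, and let $U = \{g \in P \mid \theta^n(g) \to 1\}$. If $\theta^n(g)L \to L$ in $P/L$, then $g \in UL$.
\end{lem}

\subsection{$2$-by-block-transitive groups and trees}

Following \cite{Reid}, an action preserving a partition into at least two blocks is \defbold{$2$-by-block-transitive} if it has a single orbit on ordered pairs of points from different blocks.

\begin{lem}[{see \cite[Lemma~2.3 and Corollary~2.4]{Reid}}]\label{lem:Reid}
Let $P$ act $2$-by-block-transitively on $\Omega$. Then every normal subgroup $N$ of $P$ that moves a block is transitive on $\Omega$.
\end{lem}

\begin{proof}
Take $\omega$ in a block moved by $N$. The orbit $N\omega$ is $P(\omega)$-invariant and meets another block, so it contains every point outside the block of $\omega$. Being $N$-invariant, it also contains that block.
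\end{proof}

\begin{lem}\label{lem:tree}
Let $T$ be a locally finite tree with all degrees at least $3$, and let $J \le \Aut(T)$ be closed and $2$-transitive on $\partial T$. Let $H$ be a closed normal subgroup of $J$ containing a nontrivial element that fixes a vertex. Then every line of $T$ is the axis of a hyperbolic element of $H$.
\end{lem}

\begin{proof}
Choose a vertex $x$ such that $H(x)$ moves a neighbour of $x$, and let $\mathcal{V}$ be the set of vertices at even distance from $x$.

\emph{Claim: If $P \le \Aut(T)$ is closed and $P(z)$ is transitive on $\partial T$ for all $z \in \mathcal{V}$, then any two parametrized lines with origin in $\mathcal{V}$ lie in one $P$-orbit.}

Each $P(z)$ is transitive on the spheres about $z$. Two vertices of $\mathcal{V}$ at distance $2$ are both at distance $2$ from a third, so $\mathcal{V}$ lies in one orbit. Hence so do the segments of length $4n$ starting in $\mathcal{V}$, for each $n$. The claim follows by compactness of the vertex stabilizers.

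By \cite[Lemma~3.1.1]{BM}, every vertex stabilizer in $J$ is transitive on $\partial T$, so the claim applies to $J$. Thus $J(x)$ is $2$-by-block-transitive on $\partial T$, with one block for each edge at $x$. By Lemma~\ref{lem:Reid}, $H(x)$ is transitive on $\partial T$. Conjugating by $J$, so is $H(z)$ for all $z \in \mathcal{V}$. The claim now applies to $H$, and gives a translation of length $2$ along any line.
\end{proof}

\subsection{Paths of chambers}

In any building, $\delta$ denotes the Weyl distance and $l$ the length function of the Weyl group.

\begin{lem}\label{lem:generate}
In a thick building, let $\approx$ be an equivalence relation on chambers such that $\delta(c,d) = w$ implies $c \approx d$. If the generator $s$ occurs in a reduced word for $w$, then $s$-adjacent chambers are equivalent.
\end{lem}

\begin{proof}
Write $w = w's$ with $l(w') < l(w)$. Given distinct $s$-adjacent chambers $d,d'$, take a third chamber $e$ in their panel and a chamber $c$ with $\delta(c,e) = w'$. Then $\delta(c,d) = \delta(c,d') = w$, so $d \approx d'$. It follows that $\delta(c,e) = w'$ implies $c \approx e$, and we conclude by induction on $l(w)$.
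\end{proof}

\begin{defn}
Let $w$ be a nontrivial translation in the affine Weyl group, of Euclidean length $|w|$. A \defbold{$w$-path} is a finite, infinite or bi-infinite sequence $(c_k)$ of chambers of $X$ with $\delta(c_k,c_{k+1}) = w$ for all $k$.
\end{defn}

Since $l(w^k) = kl(w)$ for $k \ge 0$, a $w$-path satisfies $\delta(c_j,c_k) = w^{k-j}$. It therefore lies in an apartment (\cite[Theorem~5.73]{AB}), and the barycentres of its chambers lie on a geodesic, at spacing $|w|$. We say the geodesic \defbold{carries} the path, and call its ends the ends of the path. All forward ends have the same type, the \defbold{type of $w$}. If $\xi$ has this type and $\xi'$ is opposite $\xi$, then any apartment with $\xi'$ and $\xi$ at infinity contains a $w$-path from $\xi'$ to $\xi$.

Every geodesic lies in an apartment. So a geodesic passing in order through the barycentres of chambers $c,d$ with $\delta(c,d)=w$ carries a $w$-path along its whole length. By (B1), it follows that taking the end is a homeomorphism from the compact space $\mathcal{P}_c$ of infinite $w$-paths starting at $c$ onto an open set of points of the type of $w$.

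\section{Cocompact groups}

\subsection{Groups fixing a vertex at infinity}

The next lemma passes triviality from one panel tree to the next. Here the inequality $m \ge 3$ is essential.

\begin{lem}\label{lem:spread}
Suppose $G$ is cocompact. Let $A$ be an apartment, let $D \subset A$ be a half-apartment, and let $u,v$ be adjacent interior vertices of the root $\partial D$. Suppose $g \in G$ fixes $D$ pointwise, and fixes pointwise arbitrarily large balls of $X$ centred in $A$. If $g$ acts trivially on $T_v$, then it acts trivially on $T_u$.
\end{lem}

\begin{proof}
For an apartment $B$ and a vertex $x$ of $\partial B$, write $Y_x(B) = Y(x',x)$, where $x'$ is opposite $x$ in $\partial B$, and write $\lambda_x(B)$ for the line of $T_x$ given by $B$.

\emph{Claim: Let $B$ be an apartment, let $u_1,v_1$ be adjacent vertices of $\partial B$, and let $h \in G$ fix $B$ pointwise. If $h$ is trivial on $T_{v_1}$ and on arbitrarily large balls of $T_{u_1}$ centred on $\lambda_{u_1}(B)$, then $h=1$.}

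On each $Y_x(B) \cong T_x \times \Rb$, the element $h$ acts only on the first factor. Suppose $h \neq 1$, and let $x \neq u_1$ be the other neighbour of $v_1$ in $\partial B$. By (B4), $h$ is nontrivial on $T_x$. So if $\gamma \subset B$ is a line ending at $x$, there is $R$ such that every point of $\gamma$ is within distance $R$ of a point moved by $h$. Since $m \ge 3$, the vertex $x$ is not opposite $u_1$, and hence $\gamma$ projects onto $\lambda_{u_1}(B)$. We may therefore choose $p_n \in \gamma$ such that $h$ fixes all points of $Y_{u_1}(B)$ within distance $n$ of $p_n$.

Choose $k_n \in G$ with $k_np_n$ bounded. Along a subsequence, $k_nB$ converges to an apartment $C$, the vertices $k_nu_1$ and $k_nv_1$ converge to adjacent vertices $u_2$ and $v_2$ of $\partial C$, and $k_nhk_n\inv$ converges to some $h'$. The choice of $R$ ensures that $h' \neq 1$. Given $q \in Y_{u_2}(C)$, by (B1) the point $k_n\inv q$ lies in $Y_{u_1}(B)$ for large $n$. It is at bounded distance from $p_n$, so it is eventually fixed by $h$. Thus $h'$ fixes $Y_{u_2}(C)$ pointwise, and in the same way it fixes $Y_{v_2}(C)$ pointwise. This contradicts (B4) and proves the claim.

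Now consider the action $\bar{g}$ of $g$ on $T_u$. Every ray of $A$ to $u$ enters $D$, so $\bar{g}$ fixes $\lambda_u(A)$ pointwise. It also fixes arbitrarily large balls centred on this line. Let $\phi$ be a chart for $Y_u(A)$, and apply Lemma~\ref{lem:charts} with $t_n=n$ and elements $g_n$ supplied by cocompactness. We obtain a map $\psi$, an apartment $B = \psi(\lambda_u(A) \times \Rb)$ and, along a subsequence, an element $h = \lim g_ngg_n\inv$. Put $u_1 = \lim g_nu$ and $v_1 = \lim g_nv$. Then $h$ fixes $B$ pointwise, and $\psi$ identifies its action on $T_{u_1}$ with $\bar{g}$.

Let $q \in Y_{v_1}(B)$, so that also $hq \in Y_{v_1}(B)$. For large $n$, both points lie in $g_nY_v(A)$ by (B1), and $hq = g_ngg_n\inv q$. The element $g_ngg_n\inv$ is trivial on $T_{g_nv}$ and has Busemann character $0$. So $q$ and $hq$ have the same coordinates in a chart for $g_nY_v(A)$, and are equal. Thus $h$ is trivial on $T_{v_1}$. By the claim $h=1$, whence $\bar{g}=1$.
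\end{proof}

\begin{prop}\label{prop:fixed}
Suppose $G$ is cocompact and fixes a vertex $v$ of $\Delta$. Then $G$ has a normal subgroup $U$ that acts trivially on $T_v$, acts sharply transitively on the vertices opposite $v$, and is Moufang at $v$. Each element of $U$ fixes a point of $X$.
\end{prop}

\begin{proof}
\emph{Claim 1: Some $b \in G$ translates a line $\gamma$ towards $v$.}

Take a chart $\phi$, a vertex $y$ of $T_v$, and $g_n \in G$ with $g_n\phi(y,n)$ bounded. Then $\bar{g}_ny$ takes finitely many values and $\beta(g_n)+n$ is bounded. So for suitable $n' > n$, the element $b = g_{n'}\inv g_n$ satisfies $\bar{b}y = y$ and $\beta(b)>0$. By (\ref{eq:chart}), $b$ translates a ray to $v$ into itself. The union of the images of this ray under the powers of $b$ is the required line.

Let $v'$ be the other end of $\gamma$.

\emph{Claim 2: $G$ is transitive on the vertices opposite $v$.}

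Let $\gamma'$ be a line from $v''$ to $v$. By cocompactness there are a constant $R$ and elements $f_n \in G$ with $d(f_n\gamma(-n),\gamma'(-n)) \le R$. Since $f_n$ fixes $v$, we have $d(f_n\gamma(t),\gamma'(t)) \le R$ for all $t \ge -n$. So $(f_n)$ is bounded, and any limit point sends $v'$ to $v''$.

Now put $U = \{g \in G \mid b^{-n}gb^n \to 1\}$. For every $g \in G$ the sequence $(b^{-n}gb^n)_{n \ge 0}$ is bounded, because $\gamma$ and $g\gamma$ both end at $v$. Hence $U$ is normal in $G$. An element of $U$ fixes pointwise a ball about $\gamma(t)$ whose radius tends to infinity as $t \to +\infty$. It therefore acts trivially on $T_v$, and fixes arbitrarily large balls centred in any given apartment with $v$ at infinity.

\emph{Claim 3: $U$ is sharply transitive on the vertices opposite $v$.}

Let $g \in G$. Lemma~\ref{lem:attract}, applied to the reverse of $\gamma$, gives $b^{-n}gb^nv' = b^{-n}gv' \to v'$. Thus all limit points of the bounded sequence $(b^{-n}gb^n)$ lie in $G(v')$. By Lemma~\ref{lem:BW} we have $G = UG(v')$, so $U$ is transitive by Claim 2. If $g \in U(v')$, then $g$ fixes $Y(v',v)$ pointwise, and in particular it fixes an apartment $A$ with $v$ at infinity. By Lemma~\ref{lem:spread} it is trivial on $T_u$ for a neighbour $u$ of $v$ in $\partial A$. So $g=1$ by (B4).

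\emph{Claim 4: $U$ is Moufang at $v$.}

Let $v$ be an interior vertex of a root $\alpha$, and let $A \neq A'$ be apartments of $X$ with $\alpha$ at infinity. Applying (B3) to the end vertices of $\alpha$, we see that $D = A \cap A'$ is a half-apartment with $\partial D = \alpha$. Take $g \in U$ sending the vertex opposite $v$ in $\partial A$ to the vertex opposite $v$ in $\partial A'$. An apartment of $\Delta$ through $v$ is determined by its two chambers at $v$ and its vertex opposite $v$, so $gA = A'$. Thus $g$ embeds $D$ isometrically in the plane $A'$. It fixes a disc of $A$, necessarily inside $D$, so it fixes $D$ pointwise. Starting from $v$ and applying Lemma~\ref{lem:spread} repeatedly, we find that $g$ is trivial on $T_u$ for every interior vertex $u$ of $\alpha$. In other words, $g \in U_\alpha$.
\end{proof}

\subsection{Exotic examples}

We deform a Bruhat--Tits building by changing the way a free subgroup of a Levi factor acts on the unipotent radical. Let $G_0$ be one of the groups in Table~\ref{table:data}, and let $X_0$ be its building. Choose a maximal parabolic subgroup $G_0(v)$ whose unipotent radical $U$ is as shown, and let $L$ be the derived group of a Levi factor $G_0(v',v)$.

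\begin{table}[ht]
\centering
\begin{tabular}{c|c|c|c|c}
type & $G_0$ & $U$ & $L$ & $S$ \\ \hline
$\tilde{A}_2$ & $\SL_3(K)$ & $K^2 \cong \Qb_p^4$ & $\SL_2(K)$ & $\SL_4(\Qb_p)$ \\
$\tilde{C}_2$ & $\Sp_4(\Qb_p)$ & $\Qb_p^3$ & $\SL_2(\Qb_p)$ & $\SL_3(\Qb_p)$ \\
$\tilde{G}_2$ & $\mathrm{G}_2(\Qb_p)$ & Heisenberg, of dimension $5$ & $\SL_2(\Qb_p)$ & $\Sp_4(\Qb_p)$
\end{tabular}
\caption{Data for the construction}\label{table:data}
\end{table}

In each case $S$ acts naturally on $U$ by automorphisms, and the conjugation action of $L$ factors through $S$. (In the last row the Lie algebra of $U$ is graded, with pieces of dimensions $4$ and $1$, and $S$ is the symplectic group of the first piece.) Choose $b$ in the centre of the Levi factor that acts on each graded piece as multiplication by a negative power of $p$. This action commutes with $S$.

Put $Y = Y(v',v) = T_v \times \Rb$, a subcomplex of $X_0$. The group $L$ acts on the first factor as on its own Bruhat--Tits tree, and $b$ translates the second factor towards $v$. Take a torsion-free cocompact lattice $\Gamma$ in $L$; it is free of finite rank at least $2$ (see \cite[II.1.5]{Serre}). Then $\Lambda = \Gamma \times \langle b \rangle$ acts freely on the simplices of $Y$, with a finite set $\Sigma$ of orbit representatives. Let $\rho_0: \Lambda \to \Aut(U)$ be the action by conjugation.

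The group $U$ is transitive on the vertices opposite $v$, is trivial on $T_v$ and has Busemann character $0$. So each $U$-orbit on $X_0$ meets $Y$ exactly once, and
\begin{equation}\label{eq:basic}
X_0 = (U \times Y)/\!\sim, \qquad (g,x) \sim (g',x) \iff g\inv g' \in U(x).
\end{equation}
The groups $U(x)$ are compact and open in $U$, and they increase as $x$ moves towards $v$.

Let $\rho: \Lambda \to \Aut(U)$ agree with $\rho_0$ on $b$, and send each free generator of $\Gamma$ to an element of $S$ near its image under $\rho_0$. Define
\[
U_{\lambda\sigma} = \rho(\lambda)(U(\sigma)) \qquad (\lambda \in \Lambda,\ \sigma \in \Sigma).
\]
Only finitely many simplices $\tau$ contain a vertex from $\Sigma$, and the stabilizer in $S$ of a compact open subgroup of $U$ is open. So if $\rho$ is close enough to $\rho_0$, then $U_\tau = U(\tau)$ for all these $\tau$. Translating by $\lambda \in \Lambda$ and using the automorphism $\rho(\lambda)\rho_0(\lambda)\inv$, we obtain the following.
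\begin{enumerate}
\item[$(*)$] For every vertex $x$ of $Y$, there is an automorphism of $U$ sending $U(\tau)$ to $U_\tau$ for all simplices $\tau$ of $Y$ containing $x$.
\end{enumerate}

We can also arrange that $\rho(\Gamma)$ is Zariski dense in $S$. Indeed, outside a countable union of proper subvarieties, an element of $S$ generates a Zariski dense subgroup of a maximal torus. By Baire's theorem we may send the first generator to such an element. Only finitely many algebraic subgroups contain a given maximal torus, and we send the second generator outside the proper ones.

Fix such a $\rho$. For $x$ in the interior of a simplex $\tau$ put $U_x = U_\tau$, and define a complex $X_\rho$ as in (\ref{eq:basic}), with $U_x$ in place of $U(x)$. The group $G_\rho = U \rtimes_\rho \Lambda$ acts on $X_\rho$, with $U$ multiplying on the left and $\lambda(g,x) = (\rho(\lambda)(g),\lambda x)$.

\begin{prop}\label{prop:examples}
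The complex $X_\rho$ is an exotic building with the same type and vertex links as $X_0$, and $G_\rho$ is a nondiscrete closed cocompact subgroup of $\Aut(X_\rho)$.
\end{prop}

\begin{proof}
The vertices of $X_\rho$ inherit types from $Y$. The link of a vertex $(g,x)$ is determined by the groups $U_\tau$ with $x \in \tau$, so by $(*)$ it is isomorphic, with its types, to the link of $x$ in $X_0$. Since the open stars of vertices cover $Y$, $(*)$ also shows that $U_{(y,t)}$ increases with $t$. Hence the maps $(g,y,t) \mapsto (g,y,t+s)$, for $s \ge 0$, define a homotopy on $X_\rho$. As $b$ expands $U$, we have $\bigcup_n U_{b^n\tau} = U$ for each simplex $\tau$. So the homotopy pushes any finite subcomplex into the contractible subcomplex $\{1\} \times Y$. Thus $X_\rho$ is connected and simply connected. A simply connected triangle complex whose links are the generalized polygons prescribed by an affine diagram of rank $3$ is a building of that type (Tits \cite{Tits81}; see \cite[Chapter~4]{Ronan}), so $X_\rho$ is a building.

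The group $G_\rho$ acts with compact open stabilizers and with finitely many orbits on simplices. The kernel of the action lies in $\bigcap_n U_{b^{-n}\tau} = \{1\}$. Hence $G_\rho$ is a nondiscrete closed cocompact subgroup of $\Aut(X_\rho)$. Keep the names $v',v$ for the ends in $X_\rho$ of the lines $\{1\} \times \{y\} \times \Rb$. Then $G_\rho$ fixes $v$ and $\Lambda$ fixes $v'$. An element of $U(v')$ fixes these lines pointwise, so $U(v') = \{1\}$.

Suppose that $X_\rho$ is Bruhat--Tits. Then it is the building of an adjoint absolutely simple group $\mathbf{H}$ of rank $2$ over a nonarchimedean local field $F$ (\cite[Chapter~28]{Weiss}). The unipotent radical $U^*$ of the parabolic subgroup of $\mathbf{H}(F)$ at $v$ is transitive on the vertices opposite $v$, and is generated by root groups $U_\alpha$ with $v$ interior to $\alpha$. By Proposition~\ref{prop:fixed}, these root groups consist of elements of $G_\rho$ that fix a point. As $\Lambda$ acts freely on $Y$, they lie in $U$. Thus $U^* \le U$, and since $U(v') = \{1\}$, in fact $U^* = U$.

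Now $U$ is torsion-free and locally pro-$p$, so $F$ is a finite extension of $\Qb_p$. Then $\mathbf{H}(F)$ has finite index in the group of all automorphisms of $X_\rho$ (\cite[\S5]{Tits74}). Hence a finite index subgroup $\Gamma_1$ of $\Gamma$ lies in the Levi subgroup $\mathbf{M}(F)$ fixing $v'$ and $v$. The action of $\mathbf{M}(F)$ on the $p$-adic Lie algebra of $U$ is a rational representation of the Weil restriction $R_{F/\Qb_p}\mathbf{M}$, which is reductive of semisimple $\Qb_p$-rank $1$. The image of this representation contains the Zariski closure of $\rho(\Gamma_1)$, and so contains $S$. This is impossible, because $S$ is semisimple of $\Qb_p$-rank at least $2$.
\end{proof}

\subsection{Minimal sets of chambers}

We return to an arbitrary $X$. Without unimodularity we have no invariant measure of full support to supply recurrence of geodesics. The two propositions of this subsection take its place.

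\begin{prop}\label{prop:minimal}
Suppose $G$ is cocompact, and let $E$ be a minimal nonempty closed $G$-invariant set of chambers of $\Delta$. Then $E$ consists of one chamber, of all chambers containing some vertex, or of all chambers.
\end{prop}

\begin{proof}
Adjacency of each type is a closed relation on a compact space. So for each $w$ in the dihedral Weyl group, the condition $\delta(c,d) \le w$ in the Bruhat order is closed. Recall that here $w' \le w$ means $w'=w$ or $l(w')<l(w)$.

Let $w$ have maximal length among the Weyl distances between members of $E$. The pairs at distance $w$ form an open subset of $E \times E$. Its projection to the first factor is open, invariant and nonempty, so it is all of $E$ by minimality.

\emph{Claim: If $c \in E$ and $\delta(c,d) = w$, then $d \in E$.}

Let $c^*$ be opposite $c$ in an apartment containing $c$ and $d$, and let $\gamma$ be a line from the midpoint of $c$ to the midpoint of $c^*$. Choose $t_n \to +\infty$ and $g_n \in G$ such that $g_n\inv\gamma(t_n)$ is bounded and $g_n\inv c$ converges, say to $c_1 \in E$. Take $d_1 \in E$ with $\delta(c_1,d_1) = w$, and let $c_1^*$ be opposite $c_1$ in an apartment containing $c_1$ and $d_1$. Then $\delta(d_1,c_1^*) = w\inv w_0$, where $w_0$ is the longest element.

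By Lemma~\ref{lem:attract} we have $g_nc_1^* \to c^*$. So a limit point $d' \in E$ of $(g_nd_1)$ satisfies $\delta(d',c^*) \le w\inv w_0$. On the other hand $l(\delta(c,d')) \le l(w)$, and $c$ is at gallery distance $m$ from $c^*$. Hence $\delta(d',c^*) = w\inv w_0$, and $d'$ lies on a minimal gallery from $c$ to $c^*$. Thus $d'$ is in the apartment spanned by $c$ and $c^*$, and $d'=d$. This proves the claim.

The claim applies equally to $w\inv$. By Lemma~\ref{lem:generate}, $E$ is therefore closed under $s$-adjacency for each generator $s$ occurring in $w$. The cases $l(w) = 0$, $l(w)=1$ and $l(w) \ge 2$ give the three alternatives.
\end{proof}

\begin{hyp}\label{hyp:free}
The closed group $G \le \Aut(X)$ is cocompact and fixes no vertex of $\Delta$.
\end{hyp}

Under this hypothesis, Proposition~\ref{prop:minimal} shows that every $G$-orbit of chambers is dense. Hence every $G$-orbit in $\Delta$ is dense among the points of its type.

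\begin{prop}\label{prop:connect}
Assume Hypothesis~\ref{hyp:free}, and let $w$ be a nontrivial translation in the affine Weyl group. Then there is $N$ such that for all chambers $c,d$ of $X$, some $w$-path of at most $N$ steps leads from $c$ to a chamber of $Gd$.
\end{prop}

\begin{proof}
Let $Q$ be the finite directed graph on the $G$-orbits of chambers, with an arc from $Gc$ to $Gd$ whenever $\delta(c,d) = w$. Directed paths in $Q$ lift to $w$-paths, so we must show that $Q$ is strongly connected. Call a chamber \emph{terminal} if its orbit lies in a strongly connected component that no arc leaves, and call a path terminal if all its chambers are. Every finite $w$-path can be extended to reach a terminal chamber, after which it stays in one component. By irreducibility, every proper standard parabolic subgroup of the affine Weyl group is finite, so every generator occurs in $w$. By Lemma~\ref{lem:generate}, $Q$ is connected as an undirected graph. It therefore suffices to show that every chamber is terminal.

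\emph{Claim 1: Let $(c_k)$ and $(d_k)$ be bi-infinite $w$-paths with the same ends $\eta',\eta$. If $(c_k)$ is terminal, then so is $(d_k)$.}

For each chamber $c$, the paths that never reach a terminal chamber form a closed nowhere dense subset of $\mathcal{P}_c$. There are countably many chambers. So for $\xi$ in a residual set $\Xi$ of points of the type of $w$, every $w$-path ending at $\xi$ is eventually terminal. The paths that contain a $G$-translate of $(c_{-n},\dots,c_n)$ for every $n$ form a residual subset of $\mathcal{P}_{c_0}$. Choose such a path with end $\xi \in \Xi$, and extend its ray to a line $\gamma$ from $\xi'$ to $\xi$.

There are then $g_n \in G$ and $t_n \to +\infty$ such that $g_n\gamma$ carries $(c_{-n},\dots,c_n)$, with $g_n\gamma(t_n)$ the barycentre of $c_0$. In particular $g_n\xi' \to \eta'$ and $g_n\xi \to \eta$. By (B1), for large $n$ the chamber $g_n\inv d_0$ lies on a $w$-path from $\xi'$ to $\xi$; moreover it is at bounded distance from $\gamma(t_n)$. These paths are parallel to $\gamma$, so each has a chamber within a bounded distance of $\gamma(0)$, and each is determined up to reindexing by that chamber. Hence a single path contains $g_n\inv d_0$ for infinitely many $n$. Since $\xi \in \Xi$, the chamber $d_0$ is terminal. The same argument applies to every $d_k$.

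Let $Z$ be the set of backward ends of terminal bi-infinite $w$-paths.

\emph{Claim 2: Every bi-infinite $w$-path with backward end $\eta' \in Z$ is terminal.}

Let $\eta$ be its forward end, and let $(c_k)$ be a terminal path with backward end $\eta'$. By (B2), some $w$-path from $\eta'$ to $\eta$ contains $c_k$ for all sufficiently negative $k$. That path is terminal, and Claim 1 applies.

The set $Z$ is nonempty and $G$-invariant, so it is dense among the points of its type. Any chamber $d$ lies on a bi-infinite $w$-path, and by (B1) we can move the backward end into $Z$ while keeping $d$ on the path. By Claim 2, $d$ is terminal.
\end{proof}

\subsection{Automorphisms fixing a horoball}

\begin{lem}\label{lem:horoball_exists}
If $G$ is nondiscrete and cocompact, then some nontrivial element of $G$ fixes a horoball pointwise.
\end{lem}

\begin{proof}
Let $D$ exceed the diameter of a chamber. Choose nontrivial $z_n \in G$ fixing a ball of radius $n$ about a vertex $o_n$. Let $x_n$ be a vertex moved by $z_n$ at minimal distance $r_n$ from $o_n$. Then $z_n$ fixes the ball of radius $r_n-D$ about $o_n$. After conjugating in $G$ and passing to a subsequence, we may assume that $x_n=x$ is constant and that $d(\cdot,o_n)-r_n$ converges to a Busemann function $f$. The sequence $(z_n)$ is now bounded. Any limit point moves $x$ and fixes $\{f < -D\}$ pointwise.
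\end{proof}

\begin{lem}\label{lem:horoball}
Let $1 \neq z \in \Aut(X)$ fix pointwise a horoball centred at $\xi$.
\begin{enumerate}[(i)]
\item Every point $v \in \Delta$ at distance $\pi/2$ from $\xi$ is a vertex, and $z$ fixes $v$ and acts nontrivially on $T_v$.
\item The fixed set of $z$ in $X$ is a closed horoball centred at $\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) A ray to a point at distance less than $\pi/2$ from $\xi$ eventually enters the horoball. So $z$ fixes every such point, and every chamber containing one. Take an apartment of $\Delta$ containing $\xi$ and $v$. Its chambers that meet the open half-circle centred at $\xi$ form a path with vertices $u_0,\dots,u_k$. Here $k=m$ if $v$ is a vertex, in which case we number so that $v=u_m$, and $k=m+1$ otherwise. The element $z$ fixes each $u_i$, and is trivial on $T_{u_i}$ for $0<i<k$, in particular for $i=1,2$. If $z$ were trivial on $T_{u_m}$, then since it fixes the opposite vertex $u_0$ it would fix the whole apartment, contrary to (B4). So $k=m$ and $z$ is nontrivial on $T_v$.

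(ii) Let $C$ be the fixed set, and let $f$ be a Busemann function at $\xi$. If an apartment $A$ has $\xi$ at infinity, then $C \cap A$ is closed and convex and contains a half-plane $\{f \le t\} \cap A$. So it is a union of level sets of $f|_A$. Every closed chamber lies in such an apartment, so $C$ meets each horosphere at $\xi$ in a relatively open and closed set. By (B6), $C$ is a union of horospheres. Since $C$ is closed, proper, and contains the ray to $\xi$ from each of its points, it is a horoball.
\end{proof}

\begin{prop}\label{prop:nontrivial}
Assume Hypothesis~\ref{hyp:free}, with $G$ nondiscrete. Then there is a type of vertex of $\Delta$ such that, for every $v$ of that type, $H_v$ contains a nontrivial element fixing a vertex of $T_v$.
\end{prop}

\begin{proof}
By the last two lemmas, some $z \in G$ has fixed set $\{f \le 0\}$, where $f$ is a Busemann function at a point $\xi_0$ whose direction is perpendicular to a wall. Thus $\xi_0$ has the type of a translation $w$, namely a product of the reflections in two parallel walls. Let $\xi$ be any point of this type, and let $(c_k)_{k \ge 0}$ and $(d_k)_{k \ge 0}$ be $w$-paths ending at $\xi$ and $\xi_0$ respectively. By Proposition~\ref{prop:connect}, for each $n$ there are $g_n \in G$ and a $w$-path
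\[
c_0,\dots,c_n,\ \dots,\ g_nd_n,\ g_nd_{n+1},\dots
\]
that takes $e_n \le N$ steps from $c_n$ to $g_nd_n$. Hence $g_n\xi_0 \to \xi$. Writing $[c]$ for the barycentre of $c$, we have
\[
f(g_n\inv[c_0]) = f([d_n]) + (n+e_n)|w| = f([d_0]) + e_n|w|,
\]
which is bounded. So along a subsequence, $f \circ g_n\inv$ converges to a Busemann function $f'$ at $\xi$, and $g_nzg_n\inv$ converges to some $z' \in G$. The element $z'$ fixes every point of $\{f'<0\}$ and moves every point of $\{f'>0\}$.

Consider the type of a vertex at distance $\pi/2$ from $\xi_0$. Every vertex $v$ of that type is at distance $\pi/2$ from some $\xi$ as above. By Lemma~\ref{lem:horoball}(i), the corresponding $z'$ fixes $v$ and is nontrivial on $T_v$. Since $z'$ fixes a half-apartment with $v$ at infinity, we have $\beta(z')=0$, and $z'$ fixes a vertex of $T_v$.
\end{proof}

\subsection{Invariance under projectivities}

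Assume Hypothesis~\ref{hyp:free}. For each of the two types of vertex of $\Delta$, fix a translation $w$ of that type. A vertex is \defbold{generic} if it is the end of an infinite $w$-path containing a $G$-translate of every finite $w$-path. There are countably many finite $w$-paths, so by Proposition~\ref{prop:connect} every finite $w$-path extends to such a path. Thus generic vertices are dense among the vertices of each type.

\begin{lem}\label{lem:transport}
Let $v$ be a generic vertex.
\begin{enumerate}[(i)]
\item If $u$ has the type of $v$ and $u'$ is opposite $u$, then $\iota H_v\iota\inv \le H_{u',u}$ for some isometry $\iota$ of $T_v$ onto $T_u$.
\item We have $H_v = H_{v',v}$ for every $v'$ opposite $v$. In particular, $H_v$ is closed.
\item Every projectivity of $T_v$ normalizes $H_v$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $v'$ be opposite $v$ and let $\phi$ be a chart for $Y(v',v)$. For some $y_0 \in T_v$, the line $\phi(y_0,\cdot)$ carries a tail of the path witnessing that $v$ is generic. Let $\gamma$ be a line from $u'$ to $u$ carrying a $w$-path. There are $g_n \in G$ and $t_n \to +\infty$ with $g_n\phi(y_0,t+t_n) = \gamma(t)$ for $|t| \le n$. Lemma~\ref{lem:charts} gives an isometry $\psi$ onto $Y(u',u)$ with $\psi(y_0,\cdot) = \gamma$. Let $\iota y \in T_u$ be the class of $\psi(y,\cdot)$. The last assertion of that lemma shows that $\iota H_v\iota\inv \le H_{u',u}$.

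(ii) In the proof of (i), take $(u',u) = (v',v)$ and $\gamma = \phi(y_0,\cdot)$. Then $\iota$ fixes $y_0$, so it lies in a compact group, and $\iota\inv$ is a limit of positive powers of $\iota$. Put $H = H_{v',v}$. Then $\iota H\iota\inv \le \iota H_v\iota\inv \le H$. As $H$ is closed, it follows that $\iota\inv H\iota \le H$. Hence $H_v \le \iota\inv H\iota \le H$.

(iii) By (ii), a perspectivity between generic vertices $x,x'$ conjugates $H_x$ to $H_{x'}$. So a projectivity passing only through generic vertices normalizes $H_v$. The normalizer is closed, so it remains to show that every projectivity is a pointwise limit of these.

Let $\pi$ be the projectivity defined by $v=v_0,v_1,\dots,v_r=v$, and let $y \in T_v$. For $1 \le j \le r$ there is a line $\gamma_j$ from $v_{j-1}$ to $v_j$, such that $\gamma_1$ represents $y$, $\gamma_r$ represents $\pi y$, and $\gamma_j$ and $\gamma_{j+1}$ share a ray to $v_j$. Choose a point $x_j$ on each shared ray, and points $x_0 \in \gamma_1$ and $x_r \in \gamma_r$, so far out that $x_{j-1}$ strictly precedes $x_j$ on $\gamma_j$ for every $j$. Let $v_0^* = v_r^* = v$, and for $0<j<r$ let $v_j^*$ be any vertex close enough to $v_j$. By (B1), each set
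\[
(v_{j-1}^*,x_{j-1}] \cup [x_{j-1},x_j] \cup [x_j,v_j^*)
\]
is a geodesic line. So the $v_j^*$ define a projectivity, which also sends $y$ to $\pi y$. Letting the $v_j^*$ tend to the $v_j$ through generic vertices completes the proof.
\end{proof}

\begin{prop}\label{prop:cocompact}
Assume Hypothesis~\ref{hyp:free}, with $G$ nondiscrete. Then $G(c)$ is cocompact for every chamber $c$ of $\Delta$.
\end{prop}

\begin{proof}
Let $v$ be a generic vertex of the type given by Proposition~\ref{prop:nontrivial}. By Lemma~\ref{lem:transport} and (B5), the normalizer of $H_v$ in $\Aut(T_v)$ is closed and $2$-transitive on $\partial T_v$. By Lemma~\ref{lem:tree}, every line of $T_v$ is the axis of a hyperbolic element of $H_v$. By Lemma~\ref{lem:transport}(i), the same holds for $H_{u',u}$ on $T_u$, for all opposite $u',u$ with $u$ of the type of $v$.

Let $A$ be an apartment. For each vertex $u$ of $\partial A$ of this type, we obtain an element of $G$ acting on $A$ as a nontrivial translation perpendicular to $u$. Since $m \ge 3$, two of these translations are independent. So $G$ induces a finite index subgroup of the lattice of type-preserving translations of $A$.

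Now let $A$ and $A'$ have $c$ at infinity, so that they share a sector $Q$ representing $c$. Choose $a,a' \in G$ translating $A$ and $A'$ respectively, which agree on $Q$ and send it into its interior. The elements $(a')^{-n}a^n$ fix $Q$ pointwise, and send any given point of $A$ into $A'$ for large $n$. A limit point lies in $G(c)$ and sends $A$ to $A'$. The apartments with $c$ at infinity cover $X$, and the stabilizer of $A$ in $G(c)$ is cocompact on $A$. Hence $G(c)$ is cocompact on $X$.
\end{proof}

\subsection{Proofs of main theorems}\label{sec:proofs}

Theorem~\ref{thm:local} is Proposition~\ref{prop:fixed} applied to the closed group $G(v)$, and Theorem~\ref{thm:examples} follows from Proposition~\ref{prop:examples}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $G$ fixes a vertex of $\Delta$, then (c) holds by Theorem~\ref{thm:local}. If $G$ fixes no vertex and is not discrete, then every vertex of $\Delta$ has a cocompact stabilizer by Proposition~\ref{prop:cocompact}, so (b) holds by Theorem~\ref{thm:local}.

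A root lies in uncountably many apartments, and $\Aut(X)$ is second countable. So a group that is Moufang at some vertex is not discrete. In case (b) the root groups generate a group transitive on the chambers of $\Delta$, so no vertex is fixed. The three cases are therefore mutually exclusive.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unimodular}]
If $G$ fixes no point of $\Delta$, then case (a) or (b) of Theorem~\ref{thm:main} holds. Discrete groups are unimodular. In case (b), $G$ contains all root groups of a Bruhat--Tits building, so it is transitive on the chambers of $X$. It is then generated by the compact stabilizers of the three edges of a chamber, and is again unimodular. Conversely, by \cite[Theorem~M]{CM13}, a closed cocompact unimodular group acting on $X$ has no fixed point at infinity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:planes}]
In a projective plane, the interior vertices of a root form a flag, and the root group consists of the elations with that centre and axis. Thus a group that is Moufang at a line makes it a translation line, and dually for a point. The first assertion now follows from Theorem~\ref{thm:main}. If a flag has a cocompact stabilizer, then by Theorem~\ref{thm:local} it consists of a translation point and a translation line. This property characterizes semifield planes (\cite[Chapter~VI]{HP}).
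\end{proof}

\end{document}
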